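# The geometric tempered fundamental group determines a hyperbolic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isomorphism between the tempered fundamental groups of two hyperbolic curves over $\mathbf C_p$ comes from a unique semilinear isomorphism of the curves. No Galois action is assumed. The same holds over every complete algebraically closed extension of $\mathbf Q_p$, after descending each curve to its smallest such field of definition. Along the way we prove resolution of nonsingularities for all hyperbolic curves over $\mathbf C_p$. As a corollary, the $p$-adic Grothendieck–Teichmüller group equals $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$.

## 1. Introduction

André [A] characterized $G_{\mathbf Q_p}$ inside $G_{\mathbf Q}$ using the tempered fundamental group. His key idea is that this group remembers the reduction of every finite étale cover, so that suitable covers detect $p$-adic absolute values. He applies this to automorphisms already known to come from $G_{\mathbf Q}$. We apply it to arbitrary isomorphisms, and answer a different question:

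*How much of a hyperbolic curve over an algebraically closed $p$-adic field is determined by its tempered fundamental group?*

Lepage states this as an unsolved problem in the introduction of [L1]. The profinite fundamental group depends only on the genus and the number of cusps.

### Previous results

* Mochizuki [M, Cor. 3.11] recovered the dual graph of the stable reduction. Lepage [L1] recovered its metric for Mumford curves.
* A hyperbolic curve $X$ satisfies *resolution of nonsingularities* (RNS) if every type 2 point of $X^{\rm an}$ is the image of a vertex of the stable marked model of some finite étale cover. Under RNS, Lepage [L2, L3] recovered the topological space underlying $X^{\rm an}$. Following work of Tamagawa, he proved RNS for Mumford curves over $\overline{\mathbf Q}_p$ and for certain related curves. Mochizuki and Tsujimura [MT] proved it for all hyperbolic curves over $\overline{\mathbf Q}_p$.
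* The isomorphism class of the curve, up to Galois conjugation, was recovered for once-punctured Tate curves over $\overline{\mathbf Q}_p$ by Lepage [L2], and for genus 0 curves over $\overline{\mathbf Q}_p$ by Tsujimura [T2].
* Tsujimura [T1] constructed a surjection from a $p$-adic Grothendieck–Teichmüller group onto $G_{\mathbf Q_p}$. By [MT], the various versions of this group coincide.

### New results

Fix $p$. A *ground field* is a complete algebraically closed valued extension of $\mathbf Q_p$, normalized by $|p|=1/p$. For a hyperbolic curve $X$ over a ground field, put $\Pi_X=\pi_1^{\rm temp}(X^{\rm an})$.

There is a smallest ground subfield $k(X)$ over which $X$ is defined. It is the completed algebraic closure of the field of moduli. Its value group is countable, and the model of $X$ over it is unique. Extension of the ground field does not change $\Pi_X$ [L1, Prop. 2.3.2]. So we lose nothing by assuming that $X$ is *minimal*, meaning that its ground field is $k(X)$. Every hyperbolic curve over $\mathbf C_p$ is minimal.

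For $X/C$ and $Y/C'$, let $\operatorname{Isom}(X,Y)$ be the set of pairs consisting of an isometric isomorphism $\sigma:C\to C'$ and a $C'$-isomorphism $X\otimes_\sigma C'\to Y$.

**Theorem A.** *Let $X/C$ and $Y/C'$ be minimal hyperbolic curves. Then the natural map*
$$\operatorname{Isom}(X,Y)\longrightarrow \operatorname{Isom}_{\rm cont}(\Pi_X,\Pi_Y)/\operatorname{Inn}(\Pi_Y)$$
*is bijective.*

In particular, for hyperbolic curves over $\overline{\mathbf Q}_p$, outer isomorphisms of geometric tempered fundamental groups correspond bijectively to isomorphisms of $\mathbf Q_p$-schemes.

**Theorem B.** *Every minimal hyperbolic curve satisfies RNS. In particular, every hyperbolic curve over $\mathbf C_p$ does.*

The proof does not use the theorem of Mochizuki and Tsujimura.

**Corollary C.** *We have $\operatorname{Out}\pi_1^{\rm temp}(\mathbf P^1_{\mathbf C_p}\smallsetminus\{0,1,\infty\})=G_{\mathbf Q_p}\times\mathfrak S_3$. André's groups $GT_p$ and $\widehat{GT}_p$ are both equal to $G_{\mathbf Q_p}$.*

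*Proof.* The first statement is a case of Theorem A. By [A, 8.6–8.7], $GT_p$ is a subgroup of this outer automorphism group which contains $G_{\mathbf Q_p}$ and centralizes $\mathfrak S_3$. As $\mathfrak S_3$ has trivial centre, $GT_p=G_{\mathbf Q_p}$. This group is compact, so it equals its closure $\widehat{GT}_p$. ∎

André obtained these last equalities only under the hypothesis $G_{\mathbf Q}=\widehat{GT}$ [A, 8.7.2].

### Method

A $\mathbf Z_p$-torsor has an associated differential form. The radii of the discs on which its finite layers split determine the absolute value of that form, up to a bounded factor. We show that, as the cover varies, these forms become dense among all differentials on a small disc (§§3–4).

An isomorphism of tempered groups therefore gives a $\mathbf Q_p$-linear map between rings of analytic functions which preserves pointwise absolute values up to a bounded factor. Such a map is automatically multiplicative (§5). This produces the field isomorphism, and canonical embeddings then produce the isomorphism of curves (§6).

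We use the following theorem of Lepage. See [L2, Thm. 3.10 and Prop. 3.11], and [L3, §4] for general ground fields and the statement about types.

**Theorem L.** *Let $X/C$ and $Y/C'$ be hyperbolic curves satisfying RNS, and let $\alpha:\Pi_X\to\Pi_Y$ be an isomorphism. There is a unique $\alpha$-equivariant homeomorphism between the Berkovich spaces of their universal pro-coverings, with cusps filled in. It preserves cusps and the types of points.*

## 2. Preliminaries

In §§2–4, $C$ is a ground field with countable value group, and $Z$ is a smooth proper connected curve of genus at least 2 over $C$. A *cover* is a connected finite étale cover. A *closed disc* is an affinoid domain $B$ with $\mathcal O(B)=C\langle t\rangle$. We put $\|h\,dt\|_B=\sup_B|h|$.

### Skeleta

We use the following standard facts; see [B1, Ch. 4], [BPR] and [ABBR].

The skeleton $\Sigma(Z)\subset Z^{\rm an}$ is the set of points having no neighbourhood isomorphic to an open disc. It is the dual graph of the stable reduction, and its complement is a disjoint union of open discs. Its vertices are its points of positive genus or of valency at least 3. Each open edge is the skeleton of an open annulus, which is a component of the complement of the vertex set in $Z^{\rm an}$. Type 3 points are dense in every edge. For a cover $\pi:Z'\to Z$,
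$$\pi^{-1}\Sigma(Z)\subset\Sigma(Z').\tag{1}$$

Let $z$ be a type 3 point on a non-separating edge. Cut $Z^{\rm an}$ at $z$ and glue $p$ copies cyclically. This gives a nontrivial $\mathbf Z/p$-torsor $\tau_z$ which is trivial over $Z^{\rm an}\smallsetminus\{z\}$. It is algebraic by GAGA.

**Lemma 2.1.** *Let $e$ be an edge of $\Sigma(Z)$. There is a cover $Z'\to Z$, split over the annulus of $e$, such that the lifts of $e$ are non-separating edges and $\Sigma(Z')$ has first Betti number at least 2.*

*Proof.* This is a standard construction. Fix an odd prime $\ell\ne p$, and normalize the stable reduction at the node $e$. The result has one or two connected components, each of arithmetic genus at least 1. Choose a connected étale $\mathbf Z/\ell$-cover of each, and glue the fibres over the two branches of the node.

The resulting étale cover lifts to the stable model, and the lift is again stable. Its dual graph has $\ell$ edges over $e$. They either all join the same two connected subgraphs, or are all attached to one connected subgraph. ∎

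### Differentials of torsors

Fix an isomorphism $\mathbf Z_p\simeq\mathbf Z_p(1)$ over each ground field. For smooth analytic curves there is a functorial $\mathbf Z_p$-linear Hodge–Tate map
$$H^1(-,\mathbf Z_p(1))\to H^0(-,\Omega^1),\qquad c\mapsto\omega_c,$$
which sends the Kummer class of a unit $f$ to $d\log f$. For proper $Z$, the forms $\omega_c$ span $H^0(Z,\Omega^1)$ over $C$. These facts follow from [S, Thm. 3.20, Prop. 3.23, Lemma 3.24] and the vanishing of $H^2(Z,\mathcal O)$. We extend the map $\mathbf Q_p$-linearly.

The next lemma is a form of Lepage's computation of splitting radii [L2, §2.2], [L3, §§1, 4].

**Lemma 2.2.** *Let $c\in H^1(Z,\mathbf Z_p)$, and let $B\subset Z^{\rm an}$ be a closed disc with coordinate $t$. Write $D(r)=\{|t|<r\}$.*

1. *If $c\bmod p^n$ restricts on $B$ to the Kummer class of a unit $u$, then $\|\omega_c-d\log u\|_B\le p^{-n}$.*
2. *Near $t=0$ we have $\omega_c=d\log f$ with $f(0)=1$. Put $\lambda(c,r)=\sup_{D(r)}|f-1|$. For all sufficiently small $r$ and all $n\ge1$,*
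$$c\bmod p^n\text{ is trivial on }D(r)\iff\lambda(c,r)\le p^{-n-1/(p-1)}.$$

*Proof.* Since $\operatorname{Pic}B=0$, the class $c\bmod p^n$ is the Kummer class of a unit $f_n$ with $f_n(0)=1$. Write $f_{n+1}=f_ng_n^{p^n}$ with $g_n(0)=1$. On $\{|t|\le r\}$, for $r<1$, we have $|g_n-1|\le r$. Hence the products $\prod_{m\ge n}g_m^{p^{m-n}}$ converge there. So $f_n$ converges on $D(1)$ to a unit $f$, and $f/f_n$ is a $p^n$-th power. Thus $\omega_c=d\log f$ near $0$.

Every unit $g$ on $B$ satisfies $\|d\log g\|_B\le1$. Therefore $\|d\log f_{n+1}-d\log f_n\|_B\le p^{-n}$. The limit of the $d\log f_n$ equals $\omega_c$ near $0$, hence on $B$. As $u/f_n$ is a $p^n$-th power, part 1 follows.

For part 2, the implication $\Leftarrow$ follows from the binomial series. For the converse we may assume $f\ne1$. Take $r$ so small that $f-1$ vanishes on $D(r)$ only at $0$. Suppose $f=g^{p^n}$ on $D(r)$, with $g(0)=1$. The image of $g$ is an open disc about $1$ containing no primitive $p$-th root of unity. Hence $|g-1|<p^{-1/(p-1)}$, and so $|f-1|=p^{-n}|g-1|<p^{-n-1/(p-1)}$. ∎

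## 3. Resolvable points

Call $a\in Z(C)$ *resolvable* if every neighbourhood of $a$ in $Z^{\rm an}$ meets $\pi(\Sigma(Z'))$ for some cover $\pi:Z'\to Z$. The resolvable points form a closed subset $S=S(Z)$ of $Z(C)$. Covers map resolvable points to resolvable points.

Lepage [L2, L3] proved the following lemma for zeros whose order is not of the form $p^m-1$. We remove that restriction by a different argument.

**Lemma 3.1.** *If $\omega_c\ne0$, then every zero of $\omega_c$ is resolvable.*

*Proof.* We may assume $c\in H^1(Z,\mathbf Z_p)$. Suppose that a zero $x$ is not resolvable. Let $E$ be the component of $Z^{\rm an}\smallsetminus\Sigma(Z)$ containing $x$. Choose a coordinate $t$ on $E$, centred at $x$, such that $B=\{|t|\le1\}$ is a closed disc meeting no $\pi(\Sigma(Z'))$.

In Lemma 2.2 we have $f=1+at^e+\cdots$ with $a\ne0$ and $e\ge2$. Define $r_n$ by $|a|r_n^e=p^{-n-1/(p-1)}$. Let $Z_n$ be a component of the torsor $c\bmod p^n$. For large $n$, it splits over $D(r_n)$.

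Let $B_n$ be a component of the preimage of $B$ in $Z_n^{\rm an}$. It lies in a component of $Z_n^{\rm an}\smallsetminus\Sigma(Z_n)$. This component is an open disc, and it maps into $E$ by (1). Inside it, $B_n$ is a compact component of $\{|t|\le1\}$. By the maximum principle, $B_n$ is a closed disc. Let $v$ be its coordinate.

Since $B_n\to B$ is étale, $dt/dv$ is a unit, so its absolute value is constant on $B_n$. Apply Cauchy's estimate to $v$ along a section $D(r_n)\to B_n$. This gives $|dt/dv|\ge r_n$. On the other hand, $c\bmod p^n$ is trivial on $B_n$, so Lemma 2.2(1) gives $\|\omega_c\|_{B_n}\le p^{-n}$. Therefore
$$\|\omega_c\|_B\le p^{-n}/r_n=O\big(p^{-n(1-1/e)}\big).$$
Letting $n\to\infty$ gives $\omega_c=0$, a contradiction. ∎

The next lemma says that a resolvable point behaves like a cusp: covers of $Z$ extract roots of a local coordinate on a surrounding annulus. Its first step is the exterior-sheet construction of [O, §§3–4].

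**Lemma 3.2.** *Let $a\in S$ and $n\ge1$, and put $\delta=p^{-n-1}$. Let $E$ be the component of $Z^{\rm an}\smallsetminus\Sigma(Z)$ containing $a$. Let $t$ be a coordinate on $E$, centred at $a$, for which $E$ has radius greater than 1. There is a cover of $Z$ on which $t$ has a $p^n$-th root over the whole preimage of*
$$A'=\{\delta^3<|t|<\delta^2\}.$$

*Proof.* Put $D_0=\{|t|<\delta^5\}$, $W=Z^{\rm an}\smallsetminus D_0$ and $A=\{\delta^5<|t|<1\}$. The domain $W$ is connected and contains $A$.

*Step 1: some cover $Z_1\to Z$ of degree greater than 1 has a section over $W$.*

Choose a cover whose skeleton meets the preimage of $D_0$. This skeleton is connected, and by (1) it is not a single point. So it contains a type 3 point $z$ over $D_0$. By Lemma 2.1 we may assume that $z$ lies on a non-separating edge.

The total space of $\tau_z$ is then a cover of $Z$ in which the preimage of $W$ is disconnected. The same holds in its Galois closure $\widehat Z$. The stabilizer $H$ of a component of that preimage is a proper subgroup of $\operatorname{Gal}(\widehat Z/Z)$. Take $Z_1=\widehat Z/H$. We use the section to regard $W$ as a domain in $Z_1^{\rm an}$.

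*Step 2: the skeleton of $A$ lies in an edge of $\Sigma(Z_1)$.*

Let $z$ be a type 3 point of the skeleton of $A$, of radius $r$. Suppose that $z\notin\Sigma(Z_1)$. Then $Z_1^{\rm an}\smallsetminus\{z\}$ has exactly two components, and one of them is an open disc.

The copy $P$ of $Z^{\rm an}\smallsetminus\{|t|\le r\}$ is connected and open, with boundary $\{z\}$. So it is one of the two components. It meets $\Sigma(Z_1)$ by (1), so the other component $Q$ is the disc. By (1), the image of $Q$ avoids $\Sigma(Z)$. This image is connected and meets $E$, so it lies in $E$. A point of $Z(C)\smallsetminus E$ then has only one preimage in $Z_1$, a contradiction.

By density, the whole skeleton of $A$ lies in $\Sigma(Z_1)$. The other points of $A$ have disc neighbourhoods. So $A$ contains no vertex, and it lies in the annulus of one edge.

By Lemma 2.1, $A$ now lifts isomorphically to a cover $Z_2$ in which its skeleton lies on a non-separating edge. We regard $A$ as a domain in $Z_2^{\rm an}$.

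*Step 3: extracting the root.*

Take a type 3 point $z$ on the skeleton of $A'$. By Poincaré duality there is $\bar c\in H^1(Z_2,\mu_p)$ with $\bar c\cup\tau_z\ne0$. This product is also nonzero on $Z_2^{\rm an}$, by the comparison theorem for proper curves [B2, §§6.1, 7.1].

Two classes have zero product if they vanish, respectively, on two open sets covering the space. As $\tau_z$ vanishes away from $z$, we conclude that $\bar c|_{A'}\ne0$.

Lift $\bar c$ to $c\in H^1(Z_2,\mu_{p^n})$. On the closed annulus $\{\delta^4\le|t|\le\delta\}$, it is the Kummer class of a unit $t^m(1+h)$, where $h=\sum_{i\ne0}h_it^i$ and $|h|<1$. On $A'$ we have $|h|<\delta$, so $1+h$ is a $p^n$-th power there. Thus $c|_{A'}$ is the Kummer class of $t^m$. Since $\bar c|_{A'}\ne0$, we have $p\nmid m$.

Take a Galois cover of $Z$ which dominates $Z_2$ and trivializes $c$. Then $t$ has a $p^n$-th root on one component over $A'$. By Galois transitivity it has one on every component. ∎

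For a closed disc $B\subset Z^{\rm an}$, consider the forms $s^*\omega_c$, where $Z'\to Z$ is a cover, $s:B\to Z'^{\rm an}$ is a section, and $c\in H^1(Z',\mathbf Q_p)$. Taking fibre products shows that they form a $\mathbf Q_p$-vector space. Let $\mathcal H(B)\subset\Omega^1(B)$ be its closure.

**Proposition 3.3.**

1. *If a nonzero element of $\mathcal H(B)$ has a zero in $B$, then $B$ meets $S$.*
2. *If $u\in C(Z)^\times$ has all its zeros and poles in $S\smallsetminus B$, then $d\log u\in\mathcal H(B)$.*

*Proof.* (1) If $h\in C\langle t\rangle$ is a nonzero non-unit and $\|h_1-h\|<\|h\|$, then $h_1$ is also a nonzero non-unit. Hence some nonzero $s^*\omega_c$ has a zero in $B$. Apply Lemma 3.1 to $Z'$.

(2) Fix $n$. Around each zero or pole $a$ of $u$, choose a disc $\{|t_a|<1\}$ as in Lemma 3.2. Take these discs disjoint from each other and from $B$. Take them so small that, on each, $u$ is a power of $t_a$ times the $p^n$-th power of a unit.

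By Lemma 3.2 there is a cover $Z'$ on which $u$ has a $p^n$-th root over each annulus $\{\delta^3<|t_a|<\delta^2\}$. Using these roots, glue the following two $\mu_{p^n}$-torsors to a torsor on $Z'^{\rm an}$:

* the Kummer torsor of $u$, over the complement of the discs $\{|t_a|\le\delta^3\}$;
* the trivial torsor, over the discs $\{|t_a|<\delta^2\}$.

The result is algebraic by GAGA. So there is a Galois cover $\widehat Z\to Z$ on which $u$ has a $p^n$-th root over $B$.

Let $\widehat B$ be a component over $B$, with stabilizer $H$. The action of $H$ on that root is given by a character $H\to\mu_{p^n}$. This character defines a class in $H^1(\widehat Z/H,\mu_{p^n})$. Its pullback by the section $s:B=\widehat B/H\to(\widehat Z/H)^{\rm an}$ is the Kummer class of $u$. Lift the class to $c\in H^1(\widehat Z/H,\mathbf Z_p(1))$. By Lemma 2.2(1), $\|s^*\omega_c-d\log u\|_B\le p^{-n}$. ∎

## 4. Resolution of nonsingularities and density

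**Theorem 4.1.** *If $Z$ is minimal and not hyperelliptic, then $S=Z(C)$.*

*Proof.* Let $\mathcal A$ be the $\mathbf Q_p$-vector space of rational differentials $\eta$ on $Z$ with the following property: for every closed disc $B$ disjoint from $S$, the form $\eta$ is regular on $B$ and lies in $\mathcal H(B)$. Since $S$ is closed, every point of $Z(C)\smallsetminus S$ lies in such a disc. Proposition 3.3 therefore gives:

* (a) $\mathcal A$ contains every $\omega_c$, and contains $d\log u$ whenever the divisor of $u$ is supported in $S$.
* (b) The zeros and poles of a nonzero element of $\mathcal A$ lie in $S$.

**Claim.** *Let $u=\eta_1/\eta_2$ be nonconstant, with $\eta_1,\eta_2\in\mathcal A$. Then*
$$k_u=\{\lambda\in C: u^{-1}(\lambda)\subset S\}$$
*is a ground subfield of $C$, and $d(u^m)\in\mathcal A$ for all $m\ge1$.*

By (b), the poles of $u$ lie in $S$. Applying (b) to $\eta_1-q\eta_2$ shows that $\mathbf Q_p\subset k_u$. The set $k_u$ is closed, because $S$ is closed and $u$ is an open map. By (a), $du/(u-\lambda)\in\mathcal A$ for all $\lambda\in k_u$. By (b) we also have:

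* (c) If $0\ne R\in C(T)$ and $R(u)\,du\in\mathcal A$, then the zeros of $R$ in $C$ lie in $k_u$.

Apply (c) to $q/(T-\lambda)+(1-q)/(T-\mu)$, for distinct $\lambda,\mu\in k_u$ and $q\in\mathbf Q_p\smallsetminus\{0,1\}$. We get $q\mu+(1-q)\lambda\in k_u$. As $0\in k_u$, it follows that $k_u$ is a $\mathbf Q_p$-vector space.

Now let $\lambda_1,\dots,\lambda_j\in k_u$. On a closed disc disjoint from $S$, the function $u$ is a unit. Expanding in geometric series gives, uniformly on that disc,
$$p^{-nj}\sum_{I\subset\{1,\dots,j\}}\frac{(-1)^{j-|I|}\,du}{u-p^n\sum_{i\in I}\lambda_i}\ \xrightarrow[n\to\infty]{}\ j!\,\lambda_1\cdots\lambda_j\,\frac{du}{u^{j+1}}.$$
So the right side lies in $\mathcal A$.

Let $P$ be a nonzero polynomial with coefficients in the ring generated by $k_u$. Since any of the $\lambda_i$ may be taken equal to 1, we get $P(u)u^{-N}du\in\mathcal A$ for large $N$. By (c), all roots of $P$ lie in $k_u$. Hence $k_u$ is an algebraically closed field.

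Finally, the divisor of $1+p^nu^m$ is now supported in $S$. Letting $n\to\infty$ in $p^{-n}d\log(1+p^nu^m)$ gives $d(u^m)\in\mathcal A$. This proves the claim.

It suffices to find $u$ as in the claim with $k_u=C$. Choose a basis $\omega_{c_1},\dots,\omega_{c_g}$ of $H^0(Z,\Omega^1)$, and put $v=\omega_{c_1}/\omega_{c_2}$. If $C=\mathbf C_p$, then $k_v=C$ and we are done.

In general, put $M=\{\eta/dv:\eta\in\mathcal A\}$. By the claim, $dv\in\mathcal A$ and $1,v\in M$. Let $\Lambda\subset C(Z)$ be the $\mathbf Q_p$-algebra generated by $M$. By polarization, $\Lambda$ is spanned over $\mathbf Q_p$ by powers of elements of $M$. The claim therefore gives $d\Lambda\subset\mathcal A$. In particular, $\Lambda$ and its fraction field $K$ are stable under $d/dv$. By the Wronskian criterion, $K$ and $C$ are linearly disjoint over $K\cap C$.

The functions $\omega_{c_i}/dv$ lie in $K$. So the ideal of the canonically embedded curve $Z$ has a finite set of generators with coefficients $\lambda_1,\dots,\lambda_r\in K\cap C$. Choose a nonzero $Q\in\Lambda$ with all $\lambda_iQ\in\Lambda$. Multiplying by $v$ if necessary, we may take $Q$ nonconstant. Then $dQ$ and all $\lambda_i\,dQ$ lie in $\mathcal A$.

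Choose $\eta\in\{\omega_{c_1},\omega_{c_2}\}$ such that $u=\eta/dQ$ is nonconstant. Applying (b) to $\eta-\lambda_i\,dQ$ and to $dQ$ shows that $\lambda_i\in k_u$. Thus $Z$ is defined over $k_u$, and minimality gives $k_u=C$. ∎

**Corollary 4.2.** *Let $Z$ be as in Theorem 4.1. Let $B\subset Z^{\rm an}$ be a closed disc whose coordinate $t$ is a rational function on $Z$. Then $\mathcal H(B)=\Omega^1(B)$.*

*Proof.* Let $P\in C[T]$. For large $n$, the function $1+p^nP(t)$ is a unit on $B$. By Theorem 4.1 and Proposition 3.3, $p^{-n}d\log(1+p^nP(t))$ lies in $\mathcal H(B)$. The limit is $P'(t)\,dt$, and such forms are dense. ∎

Call a Galois cover of a hyperbolic curve $X$ *large* if it is ramified over every cusp and its smooth compactification is non-hyperelliptic of genus at least 3.

Large covers exist. Start with a Galois cover of genus at least 2 ramified over every cusp, and take the maximal unramified abelian cover of exponent 3 of its compactification. This is not hyperelliptic, because a group acting freely on a hyperelliptic curve of genus $g$ has order dividing both $2g-2$ and $2g+2$. Any Galois cover dominating a large cover is large.

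If $X$ is minimal, so is the compactification $Z$ of a large cover. Indeed, the automorphisms of $Z$ are defined over $k(Z)$. Hence so are the quotient by the deck group and its branch locus, and therefore so is $X$.

**Proof of Theorem B.** Let $Z$ be the compactification of a large cover, and let $z\in Z^{\rm an}$ be of type 2. Choose three components of $Z^{\rm an}\smallsetminus\{z\}$. By Theorem 4.1 and (1), there is a single Galois cover $\pi:Z'\to Z$ such that $\pi(\Sigma(Z'))$ meets all three.

The graph $\Sigma(Z')$ is connected. So, for each of the three components, it contains a germ of a segment which starts at a point of $\pi^{-1}(z)$ and lies over that component. By Galois transitivity, every point of $\pi^{-1}(z)$ has valency at least 3. Such a point is a vertex of the stable model of $Z'$, and hence of the stable model marked by the cusps. ∎

## 5. Automatic multiplicativity

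The following lemma is in the spirit of the Banach–Stone theorem. Linearity is assumed only over $\mathbf Q_p$.

**Lemma 5.1.** *Let $B$ and $B'$ be closed discs over ground fields $C$ and $C'$. Let $N\subset B(C)$ be open, and let $\varphi:N\to B'(C')$ be a homeomorphism. Let $\Phi:\mathcal O(B)\to\mathcal O(B')$ be $\mathbf Q_p$-linear, with $\Phi(1)=1$ and*
$$p^{-2}|F(z)|\le|\Phi(F)(\varphi z)|\le p^2|F(z)|\qquad(F\in\mathcal O(B),\ z\in N).\tag{2}$$
*Then there is an isometric field embedding $\sigma:C\to C'$ such that $\Phi(F)(\varphi z)=\sigma(F(z))$ for all such $F$ and $z$.*

*Proof.* For $z\in N$ and $a\in C$, put $L_z(a)=\Phi(a)(\varphi z)$. The map $L_z$ is $\mathbf Q_p$-linear and injective, and $L_z(1)=1$. For fixed $a$, the value $L_z(a)$ is continuous in $z$. Applying (2) to $F-F(z)$ gives
$$\Phi(F)(\varphi z)=L_z(F(z)).\tag{3}$$

Fix $z$ and $a$, and identify points of $B(C)$ with their coordinates $t$. The quotient
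$$R=\frac{\Phi(a(t-z))}{\Phi(t-z)}$$
is a meromorphic function on $B'$, so it defines a continuous map $B'(C')\to\mathbf P^1(C')$. Let $h\in C^\times$ and $z_n=z+p^nh$. For large $n$, equation (3) and $\mathbf Q_p$-linearity give
$$R(\varphi z_n)=L_{z_n}(ah)/L_{z_n}(h).$$
In the limit, $R(\varphi z)=L_z(ah)/L_z(h)$. The left side does not depend on $h$. Comparing with $h=1$ yields $L_z(ah)=L_z(a)L_z(h)$.

Thus the restriction of $\Phi$ to $C$ is a ring homomorphism. For $a\ne0$, the function $\Phi(a)$ is therefore a unit with a $p^n$-th root for every $n$. So $\|d\log\Phi(a)\|_{B'}\le p^{-n}$ for every $n$, and $\Phi(a)$ is a constant $\sigma(a)$. Hence $L_z=\sigma$ for all $z$. Applying (2) to the powers of $a$ shows that $|\sigma(a)|=|a|$. ∎

## 6. Proof of Theorem A

By Theorem B, we may apply Theorem L to $X$ and $Y$.

### Injectivity

Suppose that two semilinear isomorphisms induce the same outer isomorphism. They have lifts to the universal pro-coverings which induce the same $\alpha$. By the uniqueness in Theorem L, they agree on points.

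Let $u$ be a nonconstant rational function on $X$, and let $u_1,u_2$ be its two transports to $Y$. Then $u_1$ and $u_2$ have the same divisor, and so do $u_1-1$ and $u_2-1$. Hence $u_1=u_2$. Nonconstant functions generate the function field, so the two isomorphisms coincide.

### Surjectivity

Let $\alpha:\Pi_X\to\Pi_Y$ be an isomorphism. For an open subgroup $U\subset\Pi_X$ of finite index, let $X_U$ and $Y_U$ be the smooth compactifications of the covers defined by $U$ and $\alpha(U)$. Theorem L gives homeomorphisms
$$\varphi_U:X_U^{\rm an}\to Y_U^{\rm an}.$$
They are compatible with the projections and map $X_U(C)$ onto $Y_U(C')$. We often omit the index. Fix a compatible system of non-cuspidal points $x_U\in X_U(C)$.

For $V\subset U$, counting points in fibres shows that $X_V\to X_U$ is étale if and only if $Y_V\to Y_U$ is. Hence $c\mapsto c'=c\circ\alpha^{-1}$ identifies $H^1(X_U,\mathbf Z_p)$ with $H^1(Y_U,\mathbf Z_p)$.

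A torsor is trivial over a connected open set exactly when the preimage of that set has as many components as the degree. So $c\bmod p^n$ is trivial over such a set $D$ if and only if $c'\bmod p^n$ is trivial over $\varphi(D)$.

**Step 1: absolute values of differentials.** *Assume that $X_U$ and $Y_U$ have genus at least 2. Let $z\in X_U(C)$, and let $b\in H^1(X_U,\mathbf Z_p)$ satisfy $\omega_b(z)\ne0$ and $\omega_{b'}(\varphi z)\ne0$. Then for all $c\in H^1(X_U,\mathbf Q_p)$,*
$$p^{-2}\left|\frac{\omega_c}{\omega_b}(z)\right|\le\left|\frac{\omega_{c'}}{\omega_{b'}}(\varphi z)\right|\le p^2\left|\frac{\omega_c}{\omega_b}(z)\right|.\tag{4}$$

By scaling, we may assume that $c$ is integral. Choose coordinate discs about $z$ and $\varphi z$. For small $r$, the set $\varphi(D(r))$ is connected and open, has one boundary point, and is relatively compact in an open coordinate disc about $\varphi z$. It is therefore an open disc centred at $\varphi z$. Its radius $\rho$ tends to 0 with $r$.

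By Lemma 2.2(2), for small $r$ the numbers $\lambda(c,r)$ and $\lambda(c',\rho)$ lie below exactly the same thresholds $p^{-n-1/(p-1)}$. Hence
$$p^{-1}\lambda(c,r)\le\lambda(c',\rho)\le p\,\lambda(c,r).$$
The same holds for $b$. As $r\to0$, the ratio $\lambda(c,r)/\lambda(b,r)$ tends to $|(\omega_c/\omega_b)(z)|$, and similarly on $Y_U$. This proves (4).

**Step 2: the field embedding.** Let $U$ be normal, and small enough that both associated covers are large. Put $x=x_U$.

The forms $\omega_c$ span the canonical system, which has no base point. So the conditions $\omega_b(x)=0$ and $\omega_{b'}(\varphi x)=0$ each define a proper subspace of $H^1(X_U,\mathbf Q_p)$. Choose an integral class $b$ outside both.

Choose a closed disc $B$ about $x$, with a rational function as coordinate, on which $\omega_b$ has no zero. Choose a closed disc $B'\subset\varphi(B)$ about $\varphi x$ on which $\omega_{b'}$ has no zero. Put $N=\varphi^{-1}(B'(C'))$.

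Consider the subgroups $V\subset U$ for which $X_V\to X_U$ is étale and has a section $s$ over $B$ with $s(x)=x_V$. They are closed under finite intersection, and their sections are compatible. Every cover of $X_U$ equipped with a section over $B$ is isomorphic to one of these.

For such $V$, the set $s(B)$ is open and closed in the preimage of $B$. So the part of $\varphi_V(s(B))$ over $B'$ is open and closed in the preimage of $B'$. It has one point over each point of $B'(C')$. It is therefore the image of an analytic section $s'$ over $B'$, and $s'\varphi=\varphi_Vs$ on $N$.

As $V$ and $c\in H^1(X_V,\mathbf Q_p)$ vary, the pairs
$$(F,G)=\left(\frac{s^*\omega_c}{\omega_b},\ \frac{s'^*\omega_{c'}}{\omega_{b'}}\right)$$
form a $\mathbf Q_p$-subspace of $\mathcal O(B)\times\mathcal O(B')$ containing $(1,1)$. By (4) on $X_V$, each pair satisfies
$$p^{-2}|F(z)|\le|G(\varphi z)|\le p^2|F(z)|\qquad(z\in N).$$
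In particular $\|G\|_{B'}\le p^2\|F\|_B$. By Corollary 4.2, the functions $F$ are dense in $\mathcal O(B)$. So $F\mapsto G$ is well defined and extends continuously to a map $\Phi$ satisfying the hypotheses of Lemma 5.1. Let $\sigma_U:C\to C'$ be the resulting embedding.

**Step 3: the isomorphism of curves.** Choose a basis $c_1,\dots,c_{2g}$ of $H^1(X_U,\mathbf Z_p)$. The forms $\omega_{c_i}$ and $\omega_{c_i'}$ define maps
$$j_U:X_U\to\mathbf P^{2g-1}_C,\qquad j'_U:Y_U\to\mathbf P^{2g-1}_{C'}.$$
These are closed embeddings, since the forms span the canonical systems and the curves are not hyperelliptic. Taking $V=U$ in Step 2 gives
$$j'_U(\varphi z)=\sigma_U(j_U(z))\qquad(z\in N).\tag{5}$$

The integral curves $j_U(X_U)\otimes_{\sigma_U}C'$ and $j'_U(Y_U)$ thus share infinitely many points, so they are equal. In particular, $Y_U$ is defined over the ground subfield $\sigma_U(C)$. By minimality, $\sigma_U$ is surjective. We obtain a $\sigma_U$-semilinear isomorphism $\psi_U:X_U\to Y_U$ with $j'_U\psi_U=\sigma_Uj_U$. It agrees with $\varphi_U$ on classical points near $x_U$.

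An element $\gamma\in\Pi_X$ acts on the $c_i$ by a matrix over $\mathbf Z_p$, and $\alpha(\gamma)$ acts on the $c'_i$ by the same matrix. Since $\sigma_U$ fixes $\mathbf Z_p$, we get
$$\psi_U\circ\gamma=\alpha(\gamma)\circ\psi_U.$$

Let $V\subset U$ be a smaller normal subgroup. Restricting (5) for $V$ to classes pulled back from $X_U$ shows that (5) for $U$ also holds near $x_U$ with $\sigma_V$ in place of $\sigma_U$. So $\sigma_V$ and $\sigma_U$ agree on the values of a nonconstant function near $x_U$. These values contain a disc in $C$, and $\mathbf Q_p$-linearity gives $\sigma_V=\sigma_U$. Moreover $\psi_V$ lies over $\psi_U$, because this holds on the infinitely many points near $x_V$.

The $\psi_U$ therefore form an $\alpha$-equivariant isomorphism of towers. It descends to the compactifications of $X$ and $Y$. It preserves cusps, because these are the branch points of a large cover. We obtain $\psi\in\operatorname{Isom}(X,Y)$ which induces the same outer isomorphism as $\alpha$ on profinite completions.

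**Step 4: return to the tempered group.** Put $\Pi=\Pi_X$. The automorphism $\psi_*^{-1}\alpha$ of $\Pi$ becomes inner on $\widehat\Pi$. It remains to show that $\Pi$ is its own normalizer in $\widehat\Pi$. Over $\mathbf C_p$ this is [A, 6.2.2]. We repeat André's argument for a general ground field.

We have $\Pi=\varprojlim\Delta_U$, where $\Delta_U$ is an extension of $\Pi/U$ by the finitely generated free group $F_U=\pi_1^{\rm top}(X_U^{\rm an})$. Each $\Delta_U$ is residually finite, so $\Pi\subset\widehat\Pi$. By the proof of Theorem B and Lemma 2.1, $F_U$ has rank at least 2 for some $U$. This persists for $V\subset U$, since $F_V$ has image of finite index in $F_U$. A free group of finite rank at least 2 is its own normalizer in its profinite completion [A, 3.2.1].

Let $g\in\widehat\Pi$ normalize $\Pi$. Write its image in $\widehat\Delta_U$ as $\delta f$, with $\delta\in\Delta_U$ and $f\in\widehat F_U$. Then $f$ normalizes $\Delta_U\cap\widehat F_U=F_U$, so $f\in F_U$ for all small $U$. Hence $g\in\varprojlim\Delta_U=\Pi$.

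Thus $\psi$ induces the outer class of $\alpha$. This proves Theorem A. ∎

## References

[A] Y. André, *On a geometric description of $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ and a $p$-adic avatar of $\widehat{GT}$*, Duke Math. J. 119 (2003), 1–39.

[ABBR] O. Amini, M. Baker, E. Brugallé, J. Rabinoff, *Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta*, Res. Math. Sci. 2 (2015).

[B1] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, AMS, 1990.

[B2] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993), 5–161.

[BPR] M. Baker, S. Payne, J. Rabinoff, *On the structure of non-Archimedean analytic curves*, Contemp. Math. 605 (2013), 93–121.

[L1] E. Lepage, *Tempered fundamental group and metric graph of a Mumford curve*, Publ. RIMS 46 (2010), 849–897.

[L2] E. Lepage, *Resolution of nonsingularities for Mumford curves*, Publ. RIMS 49 (2013); arXiv:1111.5342.

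[L3] E. Lepage, *Resolution of non-singularities and the absolute anabelian conjecture*, arXiv:2306.07058.

[M] S. Mochizuki, *Semi-graphs of anabelioids*, Publ. RIMS 42 (2006), 221–322.

[MT] S. Mochizuki, S. Tsujimura, *Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves*, preprint, version of March 2024.

[O] OpenAI, *Étale covers with a prescribed exterior sheet*, preprint, September 2026, github.com/openai/math.

[S] P. Scholze, *Perfectoid spaces: a survey*, Current Developments in Mathematics 2012, 193–227.

[T1] S. Tsujimura, *Combinatorial Belyi cuspidalization and arithmetic subquotients of the Grothendieck–Teichmüller group*, Publ. RIMS 56 (2020), 779–829.

[T2] S. Tsujimura, *On the tempered fundamental groups of hyperbolic curves of genus 0 over $\overline{\mathbf Q}_p$*, preprint RIMS-1937, 2021.
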